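\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A (Power saving for torsion)}
\newtheorem*{thmB}{Theorem B (Integral vanishing for regular characters)}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\G}{\mathbf{G}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Aa}{\mathbb{A}}
\newcommand{\fin}{\mathbf{A}^{\mathrm{fin}}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Oh}{\widehat{\mathcal{O}}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\lat}{\mathfrak{l}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\vol}{\mathrm{vol}}
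\newcommand{\tors}{\mathrm{tors}}

\begin{document}

\title[Stationary phase and torsion]{Stationary Phase and Torsion in the Cohomology of Shimura Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
How little torsion does an arithmetic group of fundamental rank zero have in its cohomology? Let $M_m$ be a compact Shimura variety, of any type, with principal level $p^m$ at $p$. We prove that $\log|H^*(M_m,\Z)_{\tors}|=O(\vol(M_m)^{1-\delta})$ for an explicit $\delta>0$. The bound covers every degree and every prime, $p$ included. It rests on an integral vanishing theorem: below the middle degree, the cohomology of a regular character of a deep congruence subgroup is killed by a power of $p$ depending only on $p$ and the dimension.
\end{abstract}

\maketitle
\setcounter{section}{-1}
\tableofcontents

\section{Introduction}

Let $\Gamma$ be a torsion-free cocompact arithmetic lattice acting on a symmetric space $X$, and let $\Gamma_m$ be congruence subgroups shrinking to the identity. Lifting a triangulation shows that
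$$\log|H^*(\Gamma_m,\Z)_{\tors}|=O([\Gamma:\Gamma_m]).$$
Bergeron and Venkatesh \cite[Conjecture 1.3]{BV} predict that the left side is $o([\Gamma:\Gamma_m])$ unless $X$ has fundamental rank 1. Lipnowski \cite{Lip} asks how large it really is in the remaining cases. For certain spaces of fundamental rank $>1$ and suitable coefficients, he bounds it below by a fractional power of the volume, assuming an estimate for mod $p$ cohomology.

The goal of this paper is an upper bound of the same shape, by a power of the volume strictly less than one, when $X$ is Hermitian. Such spaces have fundamental rank 0.

\subsection{Notational setup for statement of main results}
\subsubsection{The tower}
Let $(\G,X)$ be a Shimura datum whose Shimura varieties are compact, of complex dimension $d\geq1$. We assume that the rational points of the center are discrete in $\G(\fin)$. This holds for all adjoint data and for all data of Hodge type. Put $g=\dim\G$. Fix a prime $p$, an embedding $\G\subset\mathbf{GL}_\nu$, and a compact open subgroup $U^p$ of the finite adelic points away from $p$. For $m\geq2$, let
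$$K_m=\G(\Q_p)\cap(1+p^m\mathrm{M}_\nu(\Z_p)),\qquad M_m=\G(\Q)\backslash X\times\G(\fin)/U^pK_m.$$
Each $M_m$ is a smooth projective variety, $M_m\to M_r$ is a Galois cover with group $K_r/K_m$, and $\vol(M_m)\asymp p^{gm}$. Nothing is assumed about $\G$ at $p$.

\subsubsection{The local systems}\label{chars}
Let $\g=\mathrm{Lie}\,\G(\Q_p)$ and $\lat=\g\cap\mathrm{M}_\nu(\Z_p)$, so that $K_m=\exp(p^m\lat)$. Given $m$, we always write
$$r=\lfloor m/2\rfloor+1,\qquad n=m-r,\qquad Q=K_r/K_m.$$
Since $m\leq2r-1$, the logarithm identifies $Q$ with the abelian group $p^r\lat/p^m\lat$. Its characters are
$$\psi_\chi(k)=\zeta_{p^m}^{\chi(\log k)}\in\mu_{p^n},\qquad\chi\in\lat^\vee=\mathrm{Hom}(\lat,\Z_p),$$
with $\chi$ taken modulo $p^n$. Let $\Pp_\chi$ be the resulting $\mu_{p^n}$-torsor on $M_r$, and let $L_\chi$ be the associated local system of free rank one $\Z[\mu_{p^n}]$-modules.

Identify $\g^\vee$ with $\g$ by the trace form. Let $\Delta$ be the discriminant, that is, the invariant polynomial on $\g$ given on a Cartan subalgebra by the product of the roots. We call $\chi$ \emph{regular} if $|\Delta(\chi)|\geq p^{-m/11}$, and \emph{singular} otherwise.

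\subsection{Statement of main results}

\begin{thmA}
Let $\delta=1/(11g^2)$. As $m\to\infty$,
$$\sum_j\log|H^j(M_m,\Z)_{\tors}|=O\big(\vol(M_m)^{1-\delta}\big).$$
Moreover $\dim H^j(M_m,\F)=O(\vol(M_m)^{1-\delta})$ for $j\neq d$, uniformly over all fields $\F$.
\end{thmA}

Theorem A is deduced from the following statement.

\begin{thmB}
There is an integer $a$, depending only on $p$ and $d$, with the following property. If $m$ is sufficiently large and $\chi$ is regular, then
$$p^a\cdot H^j(M_r,L_\chi/D)=0$$
for all $j<d$ and all integers $D\geq1$.
\end{thmB}

For $D$ prime to $p$ this is outright vanishing. For $D$ a power of $p$ the groups need not vanish, because $L_\chi/p$ is an iterated extension of constant sheaves. What matters then is that $a$ depends on neither $D$ nor $m$.

\begin{rem}[Earlier work]
Power savings for rational Betti numbers are the subject of the conjecture of Sarnak and Xue \cite{SX}; see \cite{MS} for ball quotients. For torsion, Ab\'ert, Bergeron, Fr\c{a}czyk and Gaboriau \cite{ABFG} treat non-uniform lattices in degrees below the rational rank. Slutsky \cite{Sl} treats $H_1$ of higher rank lattices, saving a power of $\log\vol$ in congruence towers.

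For Shimura varieties, the theorems of Lan--Suh \cite{LS}, Caraiani--Scholze \cite{CS} and A'Campo--Hevesi--Thorne--Whitmore \cite{AHTW} restrict the weights or Hecke eigenvalues at which torsion can occur. Theorem B is of the same kind, with a condition on the restriction to $K_r$ in place of a condition on Hecke eigenvalues. Finally, the vanishing theorems of Scholze \cite{Sch2} and He \cite{He} give a power saving for the \emph{number of generators} of the $p$-primary torsion. They do not bound its order, and they say nothing about other primes.
\end{rem}

\begin{rem}[Scope]
A power of the volume is the right shape for a general bound. For instance, let $M_m$ be the product of a Shimura curve over $\Q$ and a quaternionic Shimura surface over a real quadratic field, both for adjoint groups. The surface has finite nonzero $H_1$ for large $m$, so the K\"unneth formula gives $\log|H_2(M_m,\Z)_{\tors}|\gg\vol(M_m)^{1/3}$.

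We do not determine the true exponent, and our $\delta$ is surely far from optimal. The implied constants depend on $U^p$. The method needs an algebraic structure, so it does not apply to the spaces of fundamental rank $>1$ studied in \cite{Lip}.
\end{rem}

\subsection{Main tools}
\begin{itemize}
\item[(a)] Geometric Sen theory.

The work of Liu--Zhu \cite{LZ}, Diao--Lan--Liu--Zhu \cite{DLLZ}, Pan \cite{Pan} and Rodr\'iguez Camargo \cite{RC} describes the ramification of the tower in terms of the Hodge--Tate period map. We turn this description into an estimate for the monodromy of $L_\chi$ on small $p$-adic discs.\medskip

\item[(b)] Period sheaves.

A $p$-adic disc is not acyclic for $p$-torsion coefficients. We show that it is nearly acyclic for a suitable Kummer sheaf tensored with a truncation of $\Aa_{\inf}$. The primitive comparison theorem \cite{Sch1} then returns us to finite coefficients.\medskip

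\item[(c)] The Lefschetz hyperplane theorem, applied to a divisor chosen by means of the period map.\medskip

\item[(d)] Vanishing of completed cohomology above the middle degree \cite{Sch2,He}.
\end{itemize}
Together, (a), (b) and (c) prove Theorem B. Adding (d) proves Theorem A.

\subsection{Outline}
\begin{itemize}
\item In \S\ref{heur}, we explain why Theorem B should be expected.
\item In \S\ref{disc}, we compute the cohomology of one standard disc.
\item In \S\ref{period}, we define stationary points and find an ample divisor avoiding them.
\item In \S\ref{covers}, we study the tower over small polydiscs.
\item In \S\ref{vanishing}, we prove Theorem B.
\item In \S\ref{growth}, we prove Theorem A.
\end{itemize}

\subsection{Notation used throughout}
\begin{itemize}
\item $C=\mathbb{C}_p$, with $|p|=1/p$. We fix an isomorphism $C\cong\mathbb{C}$ and compatible $p$-power roots of unity. For $\alpha=i/p^e$ we put $\zeta^\alpha=\zeta_{p^e}^i$.
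\item Through its canonical model, $M_m$ is also regarded as a rigid analytic space over $C$. Its singular and rigid \'etale cohomology with finite local coefficients agree \cite[\S3.7]{Hu}. We put $M=M_2$ and $M_\infty=\varprojlim M_m$.
\item $\Oh^+\subset\Oh$ are the completed structure sheaves on the pro-\'etale site \cite{Sch1}. A congruence modulo $p^b$ between functions means a congruence modulo $p^b\Oh^+$.
\item $\B$ is the closed unit polydisc of dimension $d$, and $p^s\B$ is the polydisc of radius $|p|^s$.
\item The letter $c$, and the constants implied by $O(\cdot)$, $\ll$ and the word ``bounded,'' may depend on the tower. They never depend on $m$, on $\chi$, or on a point of $M_\infty$.
\end{itemize}

\section{A priori predictions via stationary phase}\label{heur}

This section is motivation and is not used in the proofs.

Consider a sum $\sum_x\exp(2\pi i f(x)/p^m)$ over $x$ modulo $p^m$. On a residue class modulo roughly $p^{m/2}$, the phase is linear. Translating $x$ then multiplies the sum over that class by a root of unity, so the class contributes nothing unless it is close to a critical point of $f$. This classical argument goes back to Sali\'e's evaluation of Kloosterman sums.

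The sheaf $L_\chi$ behaves like such an exponential, with the restriction of $\chi$ to the Sen operators playing the role of $df$. For regular $\chi$, the critical points lie over finitely many small balls in a flag variety, and an ample divisor can be moved away from them. Cohomology below the middle degree injects into the cohomology of that divisor. But the restriction map passes through a neighborhood of the divisor on which everything cancels.

For coefficients prime to $p$, the cancellation is the acyclicity of a disc. For $p$-torsion coefficients, it will come from a fact familiar from Dwork's theory: a differential operator $\nabla+\alpha$ on a disc is invertible when $|\alpha|$ is large.

\section{The cohomology of a disc}\label{disc}

\subsection{The standard disc}
Let $\varpi=p^{1/2}$, and let $\D$ be the disc $|w-1|\leq|\varpi|$, with coordinate $x=(w-1)/\varpi$. On $\D$ we have
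\begin{equation}\label{log}
|\log w|\leq1,\qquad w^{p^s}=\exp(p^s\log w),\qquad|w^{p^s}-1|\leq|p|^s\qquad(s\geq2).
\end{equation}
Let $\D_\infty\to\D$ be the $\Z_p$-torsor of $p$-power roots of $w$, and let $\kappa\in H^1(\D,\Z_p)$ be its class. The generator $\gamma$ of its Galois group acts by $\gamma w^\alpha=\zeta^\alpha w^\alpha$. Being a rational subset of the perfectoid torus, $\D_\infty$ is affinoid perfectoid, and
\begin{equation}\label{decomp}
\Oh(\D_\infty)=C\langle w^{\pm1/p^\infty}\rangle\,\widehat\otimes_{C\langle w^{\pm1}\rangle}\,C\langle x\rangle=\widehat\bigoplus_{\alpha\in\Z[1/p]\cap[0,1)}C\langle x\rangle w^\alpha.
\end{equation}
Perfectoid algebras are uniform. So the lattice $\widehat\bigoplus\Oo_C\langle x\rangle w^\alpha$ lies between $p^c\Oh^+(\D_\infty)$ and $\Oh^+(\D_\infty)$.

\begin{lem}\label{easy}
There is a constant $c$ such that, for every $b\geq1$:
\begin{itemize}
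\item[(1)] every element of $p^cH^0(\D,\Oh^+/p^b)$ comes from $\Oo_C\langle x\rangle$;
\item[(2)] if $\beta\in\Oo_C$ and $\beta\kappa=0$ in $H^1(\D,\Oh^+/p^b)$, then $|\beta|\leq|p|^{b-c}$.
\end{itemize}
\end{lem}

\begin{proof}
By almost acyclicity of affinoid perfectoids \cite[Lemma 4.10]{Sch1}, the two groups are almost isomorphic to the kernel and cokernel of $\gamma-1$ on $\Oh^+(\D_\infty)/p^b$. At the cost of a bounded power of $p$, we may use the lattice above instead. On its summand of index $\alpha$, the operator $\gamma-1$ is the scalar $\zeta^\alpha-1$. This divides $p$ if $\alpha\neq0$, which gives (1). It vanishes if $\alpha=0$, and $\kappa$ corresponds to the constant function 1. This gives (2).
\end{proof}

\subsection{Truncated period sheaves}\label{ainf}
Fix $N\geq1$. Let $\xi=p-[p^\flat]$ be the usual generator of the kernel of $W(\Oo_C^\flat)\to\Oo_C$, and put
$$A=W(\Oo_C^\flat)/\xi^N,\qquad\Aa=\Aa_{\inf}/\xi^N.$$
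The sheaf $\Aa$ has no $p$-torsion, and its $\xi$-adic graded pieces are copies of $\Oh^+$. For $S$ affinoid perfectoid, put $R_S=W(\Oh^+(S)^\flat)/\xi^N$. Then $R\Gamma(S,\Aa/p^b)$ is almost isomorphic to $R_S/p^b$ \cite[\S6]{Sch1}. Here ``almost'' refers to the ideal generated by the $p$-power roots of $[p^\flat]$. An almost zero $A$-module is killed by $[p^\flat]=p-\xi$, and hence by $p^N$.

Write $R=R_{\D_\infty}$ and $P(z)=1+z+\dots+z^{p-1}$. The next computation follows the pattern of Faltings's local computations and of their $\Aa_{\inf}$ versions in \cite{BMS}. The radius of $\D$ is used in its last paragraph.

\begin{lem}\label{homotopy}
There is a bounded $A$-linear operator $h$ on $R[1/p]$ which commutes with $\gamma$ and satisfies $h\circ P(\gamma)=\xi$.
\end{lem}

\begin{proof}
Let $\mathbf{w}^\alpha\in R$ be the Teichm\"uller lift of $(w^\alpha,w^{\alpha/p},\dots)$. Let $\pi_0\in A$ lift $\varpi$; it is a unit of $A[1/p]$. Put $\mathbf{x}=(\mathbf{w}-1)/\pi_0$. Since $\mathbf{x}\in R+\xi R[1/p]$ and $\xi$ is nilpotent, the powers of $\mathbf{x}$ are bounded. So, with $E=A\langle\mathbf{x}\rangle[1/p]$, there is a continuous map
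$$\widehat\bigoplus_\alpha E\,\mathbf{w}^\alpha\longrightarrow R[1/p].$$
By \eqref{decomp} it is bijective on $\xi$-adic graded pieces. It is therefore an isomorphism of $\Q_p$-Banach spaces.

Let $\epsilon=(1,\zeta_p,\dots)$ and $t=\log[\epsilon]$. In $A[1/p]$, the element $t$ is $\xi$ times a unit. Put
$$\nabla=\mathbf{w}\frac{d}{d\mathbf{w}}=(\pi_0^{-1}+\mathbf{x})\frac{d}{d\mathbf{x}}.$$
The finite sum $\exp(t\nabla)$ is a continuous $A$-algebra automorphism of $E$ taking $\mathbf{w}$ to $[\epsilon]\mathbf{w}$. Thus $\gamma$ acts on $E\mathbf{w}^\alpha\cong E$ as $[\epsilon^\alpha]\exp(t\nabla)$.

Suppose first that the denominator of $\alpha$ is not $p$. Then $P(\gamma)$ is the scalar $P([\epsilon^\alpha])$ plus $\xi$ times an operator bounded independently of $\alpha$. Modulo $\xi$ the scalar is $P(\zeta^\alpha)$, which divides $p$ in $\Oo_C$. So the scalar divides $p^N$ in $A$. A finite geometric series now inverts $P(\gamma)$, with a bound independent of $\alpha$. On these summands we take $h=\xi P(\gamma)^{-1}$.

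There remain the finitely many $\alpha=i/p$ with $0<i<p$. For these,
$$(\gamma-1)P(\gamma)=\gamma^p-1=\exp\big(t(i+p\nabla)\big)-1=t\,(i+p\nabla)\,u,$$
where $u$ is a polynomial in $\nabla$ congruent to 1 modulo $\xi$. Modulo $\xi$, the operator $p\nabla$ is $(\varpi+px)\,d/dx$, which has norm $<1$ on $C\langle x\rangle$. Since $i$ is a unit, $i+p\nabla$ is invertible modulo $\xi$, and so is invertible on $E$. On these summands we take $h$ to be a suitable unit of $A[1/p]$ times $u^{-1}(i+p\nabla)^{-1}(\gamma-1)$.
\end{proof}

\subsection{Cancellation along the disc}
Let $\mathcal{K}$ be the rank one local system of $\Z[\mu_{p^n}]$-modules on $\D$ associated to the $\mu_p$-torsor $w^{1/p}$.

\begin{prop}\label{cancel}
There is an integer $a_0$, depending only on $p$ and $N$, such that the following holds. Let $Y$ be a smooth rigid space over $C$, and let $\mathcal{F}$ be a local system of finite $\Z[\mu_{p^n}]$-modules on $Y$.
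\begin{itemize}
\item[(1)] If $\mathcal{F}$ has order prime to $p$, then $H^*(Y\times\D,\mathcal{F}\boxtimes\mathcal{K})=0$.
\item[(2)] If $\mathcal{F}$ has $p$-power order, then $(p^{a_0}\xi)^{i+1}$ kills $H^i(Y\times\D,(\mathcal{F}\boxtimes\mathcal{K})\otimes_{\Z}\Aa)$.
\end{itemize}
\end{prop}

\begin{proof}
(1) The cover $\D'\to\D$ defined by $w^{1/p}$ is the disc $|w^{1/p}-1|\leq|\varpi|^{1/p}$. Closed discs are universally acyclic for coefficients prime to $p$ \cite[Example 0.1.1]{Hu}. So $H^*(Y\times\D',\mathcal{F})=H^*(Y,\mathcal{F})$, with trivial action of $\mu_p$. The group in question is the summand on which $\mu_p$ acts by a certain nontrivial character, and hence is zero.

(2) We use the Leray spectral sequence of $Y\times\D\to Y$. It suffices to show that $p^{a_0}\xi$ kills the cohomology of $S\times\D$, for every affinoid perfectoid $S$ in the pro-\'etale site of $Y$ on which $\mathcal{F}$ is constant. Let $F$ be the fiber of $\mathcal{F}$.

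The space $S\times\D_\infty$ is affinoid perfectoid, and
$$\Oh^+(S)/p\otimes_{\Oo_C}\Oh^+(\D_\infty)/p\longrightarrow\Oh^+(S\times\D_\infty)/p$$
is an almost isomorphism. Filtering by powers of $p$ and $\xi$, we find that $R\Gamma(S\times\D_\infty,F\otimes\Aa)$ is almost isomorphic to $F\otimes_{\Z}R_S\otimes_AR$. The cohomology of $S\times\D$ is thus almost the kernel and cokernel of $\zeta\gamma-1$ on this module, where $\zeta$ is a primitive $p$th root of unity acting on $F$.

Now $\zeta z-1$ divides $P(z)$ in $\Z[\mu_p][z]$. Choose $a_1$ so that $p^{a_1}h$ preserves $R$. By Lemma \ref{homotopy}, $p^{a_1}\xi$ kills the kernel and the cokernel. We may take $a_0=a_1+N$.
\end{proof}

\section{The period map and a Lefschetz divisor}\label{period}

\subsection{Sen operators}
Let $\Fl$ be the flag variety over $C$ attached to the Hodge cocharacter. It has dimension $d$. A point $x\in\Fl(C)$ is a parabolic subalgebra $\mathfrak{p}_x\subset\g_C$. Its nilradical $\n_x=\mathfrak{p}_x^\perp$ has dimension $d$, and these nilradicals form a subbundle $\n\subset\g\otimes\Oo_{\Fl}$. We quote the following theorem.

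\begin{thm}[\cite{LZ}, \cite{DLLZ}, \cite{RC}]\label{sen}
There are a $K_2$-equivariant map $\pi:M_\infty\to\Fl$ and a $K_2$-equivariant isomorphism over $M_\infty$
$$\Theta:T_M\otimes\Oh\xrightarrow{\ \sim\ }\pi^*\n\subset\g\otimes\Oh$$
with the following local description. The space $M$ has a finite cover by affinoids $V$ with \'etale maps $(T_1,\dots,T_d)$ to the torus $|T_i|=1$. Let $\widetilde V\to V$ be the $K_2\times\Z_p^d$-torsor obtained from $M_\infty$ and the $p$-power roots of the $T_i$. Then there are $B\in\mathrm{GL}_\nu(\Oh(\widetilde V))$ and commuting nilpotent matrices $\theta_i\in\mathrm{M}_\nu(\Oo(V))$ such that
\begin{equation}\label{senformula}
(k,\gamma_1,\dots,\gamma_d)\cdot B=k^{-1}B\exp\Big(\sum\gamma_i\theta_i\Big),\qquad\Theta_i:=\Theta\Big(T_i\frac{\partial}{\partial T_i}\Big)=B\theta_iB^{-1}.
\end{equation}
\end{thm}

Tate twists have been trivialized here. The matrices $B$ and $\theta_i$ express, in a local frame, the $p$-adic Simpson correspondence \cite[\S2]{LZ} for the local system attached to $\G\subset\mathbf{GL}_\nu$. The Hodge--Tate period map $\pi$ is due to Scholze \cite{Sch2}, and exists for all Shimura data by \cite{DLLZ}. The identification of the Sen operators with $\pi^*\n$ is \cite[\S4.2]{RC}, following Pan's work on modular curves \cite{Pan}.

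By quasi-compactness, $B^{\pm1}$ and the $\theta_i$ are bounded, and $\|\Theta_1\wedge\dots\wedge\Theta_d\|$ is bounded below.

\subsection{Stationary points}
Norm $\g_C$ by the lattice $\lat$. Through the map $x\mapsto\wedge^d\n_x$, every $x\in\Fl(C)$ has a \emph{reduction} in $\mathbb{P}(\wedge^d\lat)(\overline{\F}_p)$.

\begin{defn}
A point $y\in M_\infty(C)$ is \emph{stationary} for $\chi$ if the restriction of $\chi$ to $\n_{\pi(y)}$ has norm at most $|p|^{m/5}$.
\end{defn}

\begin{lem}\label{finite}
Let $m$ be large and $\chi$ regular. As $y$ ranges over the stationary points, the reductions of the $\pi(y)$ form a finite set.
\end{lem}

\begin{proof}
Let $H\in\g$ correspond to $\chi$. It is regular semisimple, so it lies in only finitely many $\mathfrak{p}_x$. In other words, its vector field on $\Fl$ has finitely many zeros. We show that $x=\pi(y)$ has the same reduction as one of them.

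Put $\eta=|p|^{m/5}$. Since $y$ is stationary, there is $H'\in\n_x^\perp=\mathfrak{p}_x$ with $\|H-H'\|\ll\eta$. For large $m$ we have $|\Delta(H')|=|\Delta(H)|$. The vector field of $H'$ vanishes at $x$. Its Jacobian determinant there is $\pm\det(\mathrm{ad}\,H'\mid\g_C/\mathfrak{p}_x)$, which is a product of $d$ of the factors of $\Delta(H')$. The other factors are bounded, so this determinant has absolute value $\gg|p|^{m/11}$.

By the inverse function theorem and quasi-compactness, each $x$ is the center of a coordinate polydisc, contained in its residue class, on which the vector fields of a basis of $\g$ have coefficients bounded independently of $x$. On this polydisc the vector field of $H$ is a bounded power series $F$ with
$$|F(0)|\ll|p|^{m/5},\qquad|\det F'(0)|\gg|p|^{m/11}.$$
Since $2/11<1/5$, Hensel's lemma gives a zero of $F$ in the polydisc when $m$ is large.
\end{proof}

\subsection{An ample divisor avoiding finitely many residue classes}
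For data of Hodge type, the next proposition is essentially contained in Scholze's construction of substitutes for the Hasse invariant \cite[\S IV.1]{Sch2}. We give a proof which works for all data.

\begin{prop}\label{divisor}
Let $\Sigma\subset\mathbb{P}(\wedge^d\lat)(\overline{\F}_p)$ be finite. There is a smooth ample divisor $Z\subset M$ such that, for every $y\in M_\infty(C)$ above $Z$, the reduction of $\pi(y)$ lies outside $\Sigma$.
\end{prop}

\begin{proof}
Let $\omega$ be the canonical bundle of $M$, which is ample. Choose a basis $s_0,s_1,\dots$ of the dual of $\wedge^d\lat\otimes\Oo_C$ such that $s_0$ vanishes at no point of $\Sigma$. Through $\Theta$, the $s_i$ are sections of $\omega\otimes\Oh$ over $M_\infty$ without common zero. Metrize $\omega$ by requiring $\max_i\|s_i\|=1$. The group $K_2$ acts on the $s_i$ by matrices congruent to 1 modulo $p^2$. So the metric descends to $M$, and $\|ks_i-s_i\|\leq|p|^2$ for $k\in K_2$. We seek $Z$ on which $\|s_0\|<1$.\smallskip

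\emph{Step 1: local approximation.} We claim that there are $e\geq1$, a finite affinoid cover $\{W_\alpha\}$ of $M$, and analytic sections $s_{i,\alpha}\in\omega^e(W_\alpha)$ with $\|s_{i,\alpha}-s_i^e\|\leq|p|$ above $W_\alpha$.

Let $z$ be a Berkovich point of $M$. Approximate the values of the $s_i$ at one point above $z$, to within $|p|^2$, by vectors defined over a finite extension of the residue field of the local ring at $z$. These spread out to sections $s_i'$ on a finite \'etale cover $W'$ of an affinoid neighborhood $W$ of $z$, with a single point $z'$ above $z$ \cite[\S3.4]{Be}. The function $\|s_i'-s_i\|$ is continuous on the compact Berkovich space of $W'\times_MM_\infty$. It is at most $|p|^2$ on the fiber above $z'$, because $K_2$ acts transitively on that fiber. After shrinking $W$ it is at most $|p|$ everywhere. The norm of $s_i'$ from $W'$ to $W$ is then within $|p|$ of $s_i^{[W':W]}$. Finitely many such $W$ cover $M$, and passing to a common power proves the claim. We may assume that $\omega^e$ is very ample.\smallskip

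\emph{Step 2: an integral model.} After a small perturbation, the $W_\alpha$ and $s_{i,\alpha}$ are defined over a finite extension $F$ of $\Q_p$. Take the closure of $M$ in the projective space over $\Oo_F$ given by $\omega^e$. By Raynaud's theory \cite{BL}, it has a normalized admissible blow-up $\mathcal{M}$ such that each set $W_\alpha\cap\{\|s_{i,\alpha}\|=1\}$ comes from an open subset of the special fiber. Since $\mathcal{M}$ is normal, the sections of $\omega^e$ of norm $\leq1$ form a line bundle on its formal completion. This algebraizes to a line bundle $\mathcal{L}$ on $\mathcal{M}$. For each $i$, the $s_{i,\alpha}$ glue to a section of $\mathcal{L}/p$, and these sections generate $\mathcal{L}/p$. So $\mathcal{L}$ is nef on the special fiber.

By construction, $\mathcal{M}$ carries an ample line bundle $\mathcal{H}$ whose generic fiber is $\omega^{ef}$ for some $f\geq1$. Replace $\mathcal{H}$ by a large power. Fujita's vanishing theorem \cite{Fu} on the special fiber, together with Nakayama's lemma, then gives $H^1(\mathcal{M},\mathcal{H}\otimes\mathcal{L}^j)=0$ for all $j\geq0$. The bundles $\mathcal{H}$ and $\mathcal{L}^f$ have the same generic fiber, so we may arrange $p^b\mathcal{L}^f\subset\mathcal{H}\subset\mathcal{L}^f$ for some $b$. It follows that
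$$p^b\,H^1(\mathcal{M},\mathcal{L}^j)=0\quad\text{for all }j\geq f.$$

\emph{Step 3: lifting.} Enlarge $b$ so that $j=p^b\geq f$. The $s_{0,\alpha}^{\,j}$ glue to a section of $\mathcal{L}^j/p^{b+1}$. Let $o\in H^1(\mathcal{M},\mathcal{L}^j)$ be the obstruction to lifting it. The obstruction to lifting its reduction modulo $p$ is $p^bo=0$. Thus there is an algebraic section $s$ of $\omega^{ej}$ with $\|s-s_0^{ej}\|\leq|p|$ everywhere. This inequality survives small perturbations of $s$. By Bertini's theorem, we may therefore assume that the zero locus $Z$ of $s$ is a smooth divisor. On $Z$ we have $\|s_0\|<1$.
\end{proof}

\section{The tower over small polydiscs}\label{covers}

\begin{itemize}
\item In \S\ref{tubes}, we fix neighborhoods of the diagonal of $M$.
\item In \S\ref{kummer}, we show that abelian covers have linear phase on small polydiscs.
\item In \S\ref{phase}, we show that the phase of $\Pp_\chi$ can be constant only at stationary points.
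\end{itemize}

\subsection{Tubes around the diagonal}\label{tubes}
Embed $M$ in a projective space, with its chordal ultrametric. Let $\T_s\subset M\times M$ be the quasi-compact open set of pairs at distance $\leq|p|^s$. We view it as a space over $M$ by the first projection. Refine the cover in Theorem \ref{sen} so that each $V$ lies in one of the standard unit polydiscs of projective space.

By the inverse function theorem, there are a constant $c_0$ and maps
$$\Phi:V\times\B\to V,\qquad\Phi(y,0)=y,\qquad T_i(\Phi(y,t))=T_i(y)(1+p^{c_0}t_i),$$
such that $(y,t)\mapsto(y,\Phi(y,t))$ identifies $V\times\B$ with an open neighborhood of the diagonal in $V\times M$. There is a constant $c_1$ such that, for $s\geq c_1$,
\begin{equation}\label{sandwich}
V\times p^s\B\ \subset\ \T_s|_V\ \subset\ V\times p^{s-c_1}\B,
\end{equation}
and moreover
\begin{equation}\label{stable}
\T_s|_V\text{ is stable under translation of $t$ by }p^s\B.
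\end{equation}
Indeed, $\Phi(y,\cdot)$ maps a unit polydisc into a unit polydisc, so it does not increase distances. This gives \eqref{stable} and the first inclusion. For large $s$, the set $\T_s|_V$ lies in $V\times\B$ by quasi-compactness. The functions $T_i(y')-T_i(y)$ lie in the ideal of the diagonal of $V\times V$, so they are bounded by a constant times the distance from $y$ to $y'$. This gives the second inclusion.

\subsection{Abelian covers of polydiscs}\label{kummer}
For a unit $f$, let $\mathrm{Kum}(f)$ denote the $\mu_{p^n}$-torsor of its $p^n$th roots. In the next lemma $n$ may be any positive integer.

\begin{lem}\label{linear}
Let $W$ be a smooth affinoid and $\Pp$ a $\mu_{p^n}$-torsor on $W\times\B$. Let $\Pp_0$ be the pullback to $W\times\B$ of $\Pp|_{W\times0}$. After replacing $W$ by the members of a finite affinoid cover, there are functions $\lambda_1,\dots,\lambda_d$ on $W$, with $|\lambda_i|\leq1$, such that
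\begin{itemize}
\item[(1)] $\Pp\cong\Pp_0$ on $W\times p^{n+2}\B$;
\item[(2)] $\Pp\cong\Pp_0\cdot\mathrm{Kum}(\exp\sum\lambda_it_i)$ on $W\times p^u\B$, where $u=\lceil(n+3)/2\rceil$.
\end{itemize}
\end{lem}

\begin{proof}
The torsor $\Pp$ is given by a line bundle together with a trivialization of its $p^n$th power. This line bundle is trivial on the fiber above any Berkovich point of $W$, because Tate algebras are factorial. Approximate a generator by a section defined above a neighborhood of that point. The zero locus of the section has closed image, so the section generates above a smaller neighborhood. Thus, locally on $W$, we have $\Pp=\Pp_0\cdot\mathrm{Kum}(f)$ for a unit
$$f=1+\sum\lambda_it_i+(\text{terms of degree}\geq2).$$
Since $f$ is a unit, all its coefficients have absolute value at most 1.

A function congruent to 1 modulo $p^{n+2}$ is a $p^n$th power. On $p^{n+2}\B$ we have $f\equiv1$ modulo $p^{n+2}$, which gives (1). On $p^u\B$ we have $f\exp(-\sum\lambda_it_i)\equiv1$ modulo $p^{2u-1}$, which gives (2).
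\end{proof}

Let $V_j$ be the preimage of $V$ in $M_j$.

\begin{lem}\label{lift}
There are integers $j'=j+O(\log j)$ such that, for every $j\geq2$, the map $\Phi$ lifts uniquely to
$$\Phi_j:V_j\times p^{j'}\B\to M_j\quad\text{with}\quad\Phi_j(y,0)=y.$$
\end{lem}

\begin{proof}
Uniqueness holds because polydiscs are connected. Consequently existence is local on $V_j$. The case $j=2$ is trivial.

Suppose that $\Phi_j$ exists, and let $j<i\leq2j-1$. Then $M_i\to M_j$ is a product of $\mu_{p^{i-j}}$-torsors. By Lemma \ref{linear}(1), its pullback by $\Phi_j$ becomes independent of $t$, locally on $V_j$, once the radius is multiplied by $|p|^{i-j+2}$. So we may take $i'=j'+(i-j)+2$. Any level $j$ is reached from level 2 in $O(\log j)$ such steps.
\end{proof}

\subsection{The derivative of the phase}\label{phase}

\begin{prop}\label{stationary}
Let $s=s(m)$ be integers with $s=3m/4+O(\log m)$, and let $m$ be large. Let $y\in M_\infty(C)$ lie above $y_r\in V_r(C)$. If $\Pp_\chi$ is trivial on the polydisc $\Phi_r(y_r,p^{s-c_0}\B)$, then $y$ is stationary for $\chi$.
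\end{prop}

\begin{proof}
In this proof, ``modulo $p^{b-}$'' means modulo $p^{b-O(\log m)}$. Let $y_2\in V(C)$ be the image of $y$, and lift $y$ to $\tilde y\in\widetilde V(C)$. Fix $i$. For large $j$, let
$$\phi_j:\D\to V$$
send $w$ to $\Phi(y_2,t)$, where $t_i=p^{-c_0}(w^{p^j}-1)$ and the other coordinates of $t$ vanish. By \eqref{log}, $t\in p^{j-c_0}\B$. Along $\phi_j$ we have $T_i=T_i(y_2)w^{p^j}$, and the other toric coordinates are constant.

Let $\widetilde\D$ be the universal profinite \'etale cover of $\D$, pointed above $w=1$, and let $\Pi$ be its Galois group. The map $\phi_j$ lifts to a map $\widetilde\D\to\widetilde V$ taking the base point to $\tilde y$. Pulling back \eqref{senformula} gives
\begin{equation}\label{cocycle}
\sigma B=k_\sigma^{-1}B\exp\big(p^j\kappa(\sigma)\theta_i\big)\qquad(\sigma\in\Pi),
\end{equation}
where $\sigma\mapsto k_\sigma$ is the monodromy of $M_\infty$ along $\phi_j$. By Lemma \ref{lift}, $k_\sigma\equiv1$ modulo $p^{j-O(\log j)}$. Hence also $\sigma B\equiv B$ modulo $p^{j-O(\log j)}$.\smallskip

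\emph{Step 1: $B$ is nearly constant along $\phi_s$.} Take $j=r$. Then $B$ is $\Pi$-invariant modulo $p^{m/2-}$. By Lemma \ref{easy}(1), it is congruent modulo $p^{m/2-}$ to a bounded analytic matrix on $\D$. Now $\phi_s(w)=\phi_r(w^{p^{s-r}})$, and $w^{p^{s-r}}\equiv1$ modulo $p^{m/4-}$. So along $\phi_s$ we have
\begin{equation}\label{constant}
B\equiv B(\tilde y),\qquad\Theta_i\equiv\Theta_i(y)\qquad\text{modulo }p^{m/4-}.
\end{equation}
The second congruence follows from the first, because $\theta_i$ is analytic on $V$.\smallskip

\emph{Step 2: linearization.} Take $j=s$, and rewrite \eqref{cocycle} as $k_\sigma=B\exp(p^s\kappa(\sigma)\theta_i)(\sigma B)^{-1}$. Expanding to first order gives
$$\log k_\sigma\equiv p^s\kappa(\sigma)\Theta_i-(\sigma B-B)B^{-1}\qquad\text{modulo }p^{3m/2-}.$$
Both $p^s$ and $\sigma B-B$ vanish modulo $p^{3m/4-}$. So \eqref{constant} yields
\begin{equation}\label{linearized}
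\log k_\sigma\equiv p^s\kappa(\sigma)\Theta_i(y)-(\sigma-1)\big(B\,B(\tilde y)^{-1}\big)\qquad\text{modulo }p^{m-}.
\end{equation}

\emph{Step 3: applying $\chi$.} Extend $\chi$ to a functional on $\mathrm{M}_\nu(\Z_p)$, and then $\Oh$-linearly. The torsor $\Pp_\chi$ is trivial along the lift of $\phi_s$ through $y_r$. This means that $\chi(\log k_\sigma)\equiv0$ modulo $p^m$ for all $\sigma\in\Pi$. By \eqref{linearized}, the cocycle $p^s\chi(\Theta_i(y))\kappa$ is then, modulo $p^{m-}$, the coboundary of a bounded function. Clearing a bounded denominator and applying Lemma \ref{easy}(2), we get
$$\chi(\Theta_i(y))\equiv0\qquad\text{modulo }p^{m/4-}.$$
This holds for every $i$. The $\Theta_i(y)$ form a bounded basis of $\n_{\pi(y)}$ whose exterior product is bounded below. Since $1/4>1/5$, the point $y$ is stationary.
\end{proof}

\section{Vanishing for regular characters}\label{vanishing}

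In this section we prove Theorem B. Let $m$ be large and $\chi$ regular. We may assume that $D$ is a prime power. Put $L=L_\chi/D$, and take $N=d^2+1$ in \S\ref{ainf}.

\subsection{Restriction to a divisor}
By Lemma \ref{finite} and Proposition \ref{divisor}, there is a smooth ample divisor $Z\subset M$ with no stationary point above it. Its preimage $Z_r\subset M_r$ is again smooth and ample. The complement of $Z_r$ is smooth and affine of dimension $d$, so it has no compactly supported cohomology in degrees $<d$. Hence
\begin{equation}\label{lefschetz}
H^j(M_r,L)\longrightarrow H^j(Z_r,L)\quad\text{is injective for }j<d.
\end{equation}

Put $u=\lceil(n+3)/2\rceil$ and
$$s=r'+u+c_1=3m/4+O(\log m),\qquad\T=Z_r\times_M\T_s.$$
By \eqref{sandwich}, the maps $\Phi_r$ define, locally over $Z_r$, a map
$$q:\T\to M_r$$
lifting the second projection. These local maps glue. Indeed, for large $m$ we have $s-2c_1\geq r'$. Given two charts, both lifts are then defined on the polydisc $p^{s-c_1}\B$ of the first chart, which contains the fiber of $\T$. They agree at its center, and so they agree on all of it.

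The diagonal gives a section $Z_r\to\T$, whose composite with $q$ is the inclusion of $Z_r$. So \eqref{lefschetz} factors through $H^j(\T,q^*L)$.

\subsection{Cancellation on the tube}

\begin{prop}\label{tube}
Let $j<d$. If $p\nmid D$, then $H^j(\T,q^*L)=0$. If $D$ is a power of $p$, then $(p^{a_0}\xi)^{d^2}$ kills $H^j(\T,q^*L\otimes\Aa)$.
\end{prop}

\begin{proof}
Apply Lemma \ref{linear}(2) to $\Phi_r^*\Pp_\chi$ on $(Z_r\cap V_r)\times p^{r'}\B$. We obtain a finite cover of $Z_r$ by affinoids $W$, with functions $\lambda_i$ on $W$, such that
\begin{equation}\label{phaseformula}
\Phi_r^*\Pp_\chi\cong\Pp_0\cdot\mathrm{Kum}\Big(\exp\big(p^{-r'}\textstyle\sum\lambda_it_i\big)\Big)\quad\text{on }W\times p^{r'+u}\B\supset\T|_W.
\end{equation}
Here $\Pp_0$ is pulled back from $W$.

Put $b=r'+n-1-s$. We claim that at every $z\in W(C)$ there is an $i$ with $|\lambda_i(z)|\geq|p|^b$. If not, the exponential in \eqref{phaseformula} is congruent to 1 modulo $p^{n+2}$ on $\{z\}\times p^{s+3}\B$. So $\Pp_\chi$ is trivial on that polydisc. By Proposition \ref{stationary}, the points above $z$ are stationary, contrary to the choice of $Z$. This proves the claim. After refining the cover, we may therefore assume that on each $W$ a single $\lambda_i$ satisfies $|\lambda_i|\geq|p|^b$ everywhere.

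Let $W'$ be any intersection of members of the cover, contained in $W$, say. Put $Y=\T|_{W'}$. Define
$$\tau:Y\times\D\to Y,\qquad t_i\longmapsto t_i+p^{r'+n-1}\lambda_i^{-1}\log w,$$
leaving the point of $W'$ and the other coordinates unchanged. The displacement has absolute value at most $|p|^s$, so $\tau$ is well defined by \eqref{stable}. By \eqref{log}, pulling back by $\tau$ multiplies the exponential in \eqref{phaseformula} by $w^{p^{n-1}}$. Therefore
$$\tau^*q^*L\cong q^*L\boxtimes\mathcal{K}.$$
Since $\tau$ is the identity on $Y\times\{1\}$, the map $\tau^*$ is injective on cohomology, with or without the factor $\Aa$. We apply Proposition \ref{cancel}. If $p\nmid D$, it gives $H^*(Y,q^*L)=0$. Otherwise it shows that $(p^{a_0}\xi)^d$ kills the cohomology of $q^*L\otimes\Aa$ on $Y$ in degrees $<d$.

The \v{C}ech spectral sequence of the cover $\{\T|_W\}$ has at most $d$ terms in total degree $j<d$. The proposition follows.
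\end{proof}

\subsection{Return to finite coefficients}

\begin{proof}[Proof of Theorem B]
If $p\nmid D$, the injection \eqref{lefschetz} factors through zero, and we are done.

Let $D$ be a power of $p$, and put $H=H^j(Z_r,L)$. Since $Z_r$ is smooth and proper, the map
$$H\otimes_{\Z_p}A\longrightarrow H^j(Z_r,L\otimes\Aa)$$
is an almost isomorphism. For $\F_p$-local systems and the sheaf $\Oh^+/p$, this is the primitive comparison theorem \cite[Theorem 5.1]{Sch1}. Our case follows by filtering by powers of $p$ and $\xi$. In particular, the kernel is killed by $p^N$.

Let $\eta\in H$ be the restriction of a class on $M_r$. It is pulled back from $\T$, so Proposition \ref{tube} gives
$$p^a\eta\otimes\xi^{N-1}=0\quad\text{in }H\otimes A,\qquad\text{where }a=a_0d^2+N.$$
The ideal $\xi^{N-1}A$ is isomorphic to $\Oo_C$, and $A/\xi^{N-1}$ is flat over $\Z_p$. So the map $H\otimes\Oo_C\to H\otimes A$ given by $\xi^{N-1}$ is injective. The map $H\to H\otimes\Oo_C$ is injective by faithful flatness. Hence $p^a\eta=0$, and \eqref{lefschetz} completes the proof.
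\end{proof}

\section{Growth of torsion}\label{growth}

Theorem B controls the regular characters of $Q$. We now show that the singular characters are rare, and that passing from $\Z[Q]$ to its characters loses little at the prime $p$.

\subsection{Three estimates}
For large $m$, whether $\chi$ is regular depends only on $\chi$ modulo $p^n$. Regularity is also preserved by $\Z_p^\times$, since $\Delta$ is homogeneous. So the singular characters of $Q$ form a Galois-stable set.

\begin{lem}\label{rare}
The proportion of characters of $Q$ which are singular is $O(p^{-m/(11(g-1))})$.
\end{lem}

\begin{proof}
The polynomial $\Delta$ is nonzero and homogeneous, of degree $e\leq g-1$. Choose a basis of $\lat^\vee$ whose first vector is not a zero of $\Delta$. Fix all coordinates but the first. Then $\Delta$ becomes a polynomial of degree $e$ in one variable, with a fixed leading coefficient. If its absolute value is less than $p^{-m/11}$, the variable is within $O(p^{-m/(11e)})$ of one of its $e$ roots.
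\end{proof}

\begin{lem}\label{modp}
For $j\neq d$, we have $\dim H^j(M_m,\F_p)\ll p^{-m}\vol(M_m)$.
\end{lem}

\begin{proof}
For $j>d$ we have $\varinjlim_mH^j(M_m,\F_p)=0$. This is due to Scholze \cite{Sch2} for data of Hodge type and to He \cite{He} in general. So the completed homology $\varprojlim H_j(M_m,\F_p)$ vanishes.

In a principal $p$-adic analytic tower over a finite complex, the $j$th mod $p$ Betti number divided by the degree of the cover equals the Iwasawa rank of completed homology plus $O(p^{-m})$; see \cite{CE} and \cite[Theorem 1.1 and \S3]{BLLS}. Applying this over each component of $M$ gives the lemma for $j>d$. Poincar\'e duality gives it for $j<d$.
\end{proof}

\begin{lem}[Gabber; see \cite{So}]\label{gabber}
Let $\Lambda\subset\Z^I$ have rank $\rho$ and be generated by vectors of Euclidean length at most $b$. Then $|(\Z^I/\Lambda)_{\tors}|\leq b^\rho$.
\end{lem}

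\begin{proof}
By Hadamard's inequality, $\Lambda$ has covolume at most $b^\rho$. Its saturation has covolume at least 1.
\end{proof}

\subsection{The growth theorem}

\begin{proof}[Proof of Theorem A]
Lift a fixed triangulation of $M$ to $M_m$, and let $C^\bullet$ be the integral cochain complex. It is a complex of free $\Z[Q]$-modules, of $\Z$-rank $O(\vol(M_m))$, and its differential $\partial$ has bounded norm. Let $e\in\Q[Q]$ be the idempotent of the set of singular characters, and put $\mathbf{e}=|Q|e\in\Z[Q]$. By Lemma \ref{rare}, the subcomplex $\mathbf{e}C^\bullet$ has rank
\begin{equation}\label{rank}
\rho\ll p^{-m/(11(g-1))}\vol(M_m).
\end{equation}

Let $\psi=\psi_\chi$ be regular, and let $e_\psi\in\Q[Q]$ be the idempotent of its Galois orbit. Multiplication by $|Q|e_\psi$ on $\Z[Q]$ is the composite of the $Q$-equivariant maps
$$\Z[Q]\xrightarrow{\ \psi\ }\Z[\psi]\longrightarrow\Z[Q],\qquad\text{the second being }z\mapsto\sum_{k\in Q}\mathrm{Tr}\big(z\psi(k)^{-1}\big)k.$$
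The local system $L_\chi$ is a direct sum of copies of the one with fiber $\Z[\psi]$. So by Theorem B, $p^a|Q|e_\psi$ kills $H^j(M_m,\Z/D)$ for $j<d$. Summing over the regular orbits,
\begin{equation}\label{killed}
p^a(|Q|-\mathbf{e})\cdot H^j(M_m,\Z/D)=0\qquad(j<d,\ D\geq1).
\end{equation}

Take $D=\ell$, a prime different from $p$. Then \eqref{killed} shows that $e$ acts as the identity on $H^j(M_m,\F_\ell)$, so this space has dimension at most $\rho$. Together with Lemma \ref{modp}, Poincar\'e duality and the universal coefficient theorem, this proves the assertion about Betti numbers.

Now let $j<d$ and $T=H^{j+1}(M_m,\Z)_{\tors}$. This group is a quotient of $H^j(M_m,\Z/D)$ for a suitable $D$. Write $p^b=p^a|Q|$, so that $b=O(m)$. By \eqref{killed}, $p^bT=p^a\mathbf{e}T$. Therefore
$$|T|\leq|T[p^b]|\cdot|\mathbf{e}T|.$$
We estimate the two factors in turn.
\begin{itemize}
\item The group $T[p]$ is a quotient of $H^j(M_m,\F_p)$. By Lemma \ref{modp},
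$$\log|T[p^b]|\leq b\log|T[p]|\ll m\,p^{-m}\vol(M_m).$$
\item The action of $\mathbf{e}$ on $T$ factors through the torsion subgroup of $H^{j+1}(\mathbf{e}C^\bullet)$, which embeds in $C^{j+1}/\partial\mathbf{e}C^j$. The idempotent $e$ is an orthogonal projection, so $\partial\mathbf{e}C^j$ is generated by vectors of length $O(|Q|)$. By Lemma \ref{gabber} and \eqref{rank},
$$\log|\mathbf{e}T|\ll m\,p^{-m/(11(g-1))}\vol(M_m).$$
\end{itemize}
Since $\vol(M_m)\asymp p^{gm}$, we conclude that
$$\log|T|\ll p^{-m/(11g)}\vol(M_m)\asymp\vol(M_m)^{1-1/(11g^2)}.$$
This bounds the torsion in degrees $i\leq d$. By Poincar\'e duality, the torsion subgroups in degrees $i$ and $2d+1-i$ have the same order, which accounts for the remaining degrees.
\end{proof}

\end{document}
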